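\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title{\bf Sharp thresholds for reaction-diffusion equations with square integrable data in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the transition from extinction to propagation for $u_t=\Delta u+f(u)$ in $\R^N$ is sharp along every increasing family of bounded nonnegative $L^2$ data. The dimension is arbitrary, and the data need no symmetry. The result holds for every unbalanced bistable and every ignition nonlinearity of class $C^1$. It also holds for every monostable nonlinearity, provided that for $N\ge3$ it is of class $C^5$ near zero. In the ignition case nothing is assumed about the shape of $f$ above the ignition temperature, which is new even for compactly supported data on the line.
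\end{abstract}

\section{Introduction}

This paper concerns the Cauchy problem
\begin{gather}
u_t=\Delta u+f(u),\qquad x\in\R^N,\ t>0,\label{main}\\
u(\cdot,0)=\phi\ge0,\qquad \phi\in L^2(\R^N)\cap L^\infty(\R^N),\label{initial}
\end{gather}
where $N\ge1$, $f\in C^1([0,\infty))$ and, for some $\theta\in[0,1)$,
\begin{equation}
f(0)=f(1)=0,\quad f>0\text{ on }(\theta,1),\quad f<0\text{ on }(1,\infty),\quad\int_0^1f>0.
\end{equation}
We always assume that $f$ is \emph{bistable} ($\theta>0$ and $f<0$ on $(0,\theta)$), \emph{monostable} ($\theta=0$) or of \emph{ignition} type ($\theta>0$ and $f=0$ on $[0,\theta]$). \emph{Extinction} means that $u\to0$ uniformly as $t\to\infty$, and \emph{propagation} means that $u\to1$ locally uniformly. A solution with neither behavior is a \emph{threshold solution}. The question is whether the threshold is sharp, in the following sense.
\begin{enumerate}
\item[(ST)] If $\phi\le\psi$ are distinct data satisfying \eqref{initial}, then the solution starting from $\phi$ goes extinct or the solution starting from $\psi$ propagates.
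\end{enumerate}
Under (ST), every strictly increasing family of data $\phi_\lambda$, $\lambda>0$, has a value $\lambda^*\in[0,\infty]$ with extinction for $\lambda<\lambda^*$ and propagation for $\lambda>\lambda^*$.

The question goes back to Kanel' \cite{K}. For $N=1$ it was answered by Zlato\v s \cite{Z} for characteristic functions of intervals, and by Du and Matano \cite{DM} for compactly supported data. In the ignition case both papers need $f$ to be nondecreasing just above $\theta$. Pol\'a\v cik \cite{P} treated compactly supported data in $\R^N$ when $f'(0)<0$.

Muratov and Zhong \cite{MZ1} introduced an energy method for $L^2$ data. They obtained sharp thresholds for all three types of $f$ when $N=1$ and the data are symmetric decreasing. In \cite{MZ2} they passed to radial decreasing data in $\R^N$, under further hypotheses. For ignition nonlinearities with $N\le2$ they assumed convexity near $\theta$. For bistable nonlinearities, and for ignition nonlinearities with $N\ge3$, they assumed that the set of ground states is totally disconnected, and they asked whether this can be relaxed. Without symmetry or compact support, sharpness was proved by Matano and Pol\'a\v cik \cite{MP} in the one-dimensional bistable case, for data vanishing at infinity. For $N\ge3$, Restrepo \cite{R} recently obtained convergence and threshold results for $H^1$ data and a class of nonlinearities with $f'(0)<0$ and a unique non-degenerate ground state. Further references are in \cite{ADF,ADHR}.

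We show that (ST) holds in every dimension for all bistable and all ignition nonlinearities. It holds for all monostable nonlinearities if $N\le2$, and under a condition at $u=0$ if $N\ge3$. That condition is automatic when $f$ is of class $C^5$ near zero. So \emph{for smooth $f$ the threshold is always sharp}. Two things are left open: we do not remove that condition for rougher monostable $f$, and we do not prove that threshold solutions converge.

Most cases rest on the linear instability of the steady states seen by a threshold solution. This mechanism is absent for ignition nonlinearities with $N\le2$, where those states are constants at which $f'=0$. There we show that all threshold solutions obey one asymptotic law, with a constant depending only on $\theta$. We then show that an interval of threshold solutions would force the constant to vary.

Section \ref{s:prelim} collects the variational tools. Sections \ref{s:bi}, \ref{s:mono} and \ref{s:ign} treat the three types of nonlinearity, with the sharp threshold results in Theorems \ref{t:bi}, \ref{t:mono} and \ref{t:ign}. The asymptotic law is Theorem \ref{t:law}.

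\section{Preliminaries}\label{s:prelim}

We write $\|\cdot\|$ for the $L^2$ norm, $G$ for the heat kernel, and $F(u)=\int_0^uf$. The positive constants $c,C$ may depend on the solution. For $N\ge3$ we set $2^*=2N/(N-2)$ and $p_S=2^*-1$.

We use the standard regularity theory as in \cite{MZ1,MZ2}. In particular, $u\in C((0,\infty);H^2)$. For $t\ge1$ the functions $u,\nabla u,D^2u,u_t$ are bounded and uniformly H\"older continuous, and $u\to0$ as $|x|\to\infty$, locally uniformly in $t$. Also $\limsup_{t\to\infty}\|u\|_\infty\le1$. The first derivatives of $u$ are annihilated by
\[
L=\partial_t-\Delta-f'(u).
\]
Solutions of $Lw=0$ are always taken bounded on finite time intervals. The nonnegative ones satisfy
\begin{equation}\label{kernel}
e^{-C\tau}G(\tau)*w(t)\le w(t+\tau)\le e^{C\tau}G(\tau)*w(t).
\end{equation}
The upper bound also applies to $|u_t|$ and to the difference of two ordered solutions of \eqref{main}.

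\begin{prop}[Aronson and Weinberger \cite{AW}]\label{p:aw}
For each $\delta\in(\theta,1)$ there is $R_\delta$ with the following property. If $u\ge\delta$ on a ball of radius $R_\delta$ at some time, then $u\to1$ uniformly on $\{|x|\le ct\}$ for some $c>0$. If $f'(0)>0$, every nonzero solution propagates.
\end{prop}

From now on we may assume $f'(0)\le0$. For $\mathbf c\in\R^N$ let
\[
\Phi_{\mathbf c}[\zeta]=\int_{\R^N}e^{\mathbf c\cdot x}\Big(\frac12|\nabla\zeta|^2-F(\zeta)\Big)dx,\qquad E=\Phi_0.
\]
Then $\frac d{dt}E[u]=-\|u_t\|^2$, and we put $E_\infty=\lim_{t\to\infty}E[u(t)]$. Muratov \cite{M} observed that \eqref{main}, in the frame moving with velocity $\mathbf c$, is the gradient flow of $\Phi_{\mathbf c}$. So $e^{-|\mathbf c|^2t}\Phi_{\mathbf c}[z(t)]$ is nonincreasing for solutions $z$ with compactly supported $H^1$ data. The next lemma is a variant of the propagation criterion of \cite{MZ1,MZ2}.

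\begin{lemma}\label{l:pos}
Suppose that $u$ does not propagate. If $\zeta\in H^1$ has compact support and $0\le\zeta\le u(t_0)$ for some $t_0$, then $\Phi_{\mathbf c}[\zeta]\ge0$ for all $\mathbf c$.
\end{lemma}

\begin{proof}
By continuity we may take $\mathbf c\ne0$. Choose $\delta\in(\theta,1)$ with $F(a)\le|\mathbf c|^2a^2/8$ on $[0,\delta]$. The solution $z$ starting from $\zeta$ does not propagate. Let $\operatorname{supp}\zeta\subset B_R$. If $|x'|\ge|x|+2R$, the hyperplane bisecting $x$ and $x'$ misses $B_R$, so reflection gives $z(x,t)\ge z(x',t)$, as in \cite{J}. By Proposition \ref{p:aw}, $z\le\delta$ outside $B_{R_\delta+2R}$ for all $t$. Since $\int e^{\mathbf c\cdot x}|\nabla z|^2\ge\frac14|\mathbf c|^2\int e^{\mathbf c\cdot x}z^2$, we get $\Phi_{\mathbf c}[z(t)]\ge-C$. Hence $\Phi_{\mathbf c}[\zeta]\ge-Ce^{-|\mathbf c|^2t}$ for all $t$.
\end{proof}

By truncation, $E[\zeta]\ge0$ also holds without compact support. A \emph{profile} of $u$ is a $C^2_{loc}$ limit of $u(x_n+\cdot,t_n)$ with $x_n\in\R^N$ and $t_n\to\infty$.

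\begin{prop}\label{p:energy}
If $u$ propagates, then $E_\infty=-\infty$. Otherwise $E_\infty\ge0$,
\begin{equation}\label{slow}
\|u(t)\|=o(\sqrt t),\qquad\sum_{n\ge1}\|u_t(n)\|^2<\infty,\qquad\|u_t(t)\|_\infty\to0,
\end{equation}
and every profile is a steady state $U$ with $0\le U\le1$, $U\not\equiv1$.
\end{prop}

\begin{proof}
If $E_\infty$ is finite, then $\int_1^\infty\|u_t\|^2<\infty$. This gives \eqref{slow}, by \eqref{kernel} and the bound $\|u(t)\|\le\|u(T)\|+(t\int_T^\infty\|u_t\|^2)^{1/2}$. A propagating solution has $\|u(t)\|^2\ge ct^N$, so its $E_\infty$ is not finite. The rest follows from Lemma \ref{l:pos} and Proposition \ref{p:aw}.
\end{proof}

A steady state $U$ is \emph{unstable} if $-\Delta-f'(U)$ has a negative Dirichlet eigenvalue in some ball, and \emph{stable} otherwise. We need the following known Liouville property.

\begin{prop}\label{p:liou}
A bounded stable steady state with $\int_{B_R}|\nabla U|^2=O(R^2)$ is a monotone function of one Cartesian coordinate, after a rotation.
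\end{prop}

Indeed, the linearized equation has a positive solution $\varphi$, and $\nabla U/\varphi$ is constant by the theorem of Berestycki, Caffarelli and Nirenberg \cite{BCN}, in the form \cite[Proposition 2.1]{AC}.

An \emph{unstable family} is a set of steady states with values in $[0,1]$ which is compact in $C^2_{loc}$ and whose nonzero members are unstable. The next lemma uses the eigenfunction barrier of \cite{MZ1}; see also \cite{N} for the linearization at a threshold solution.

\begin{lemma}\label{l:local}
Let $\cP$ be an unstable family and $\eta>0$. There is $E_*>0$, and for all $R,M\ge1$ there is $T\in\mathbb N$, such that the following holds. Suppose that $u$ does not propagate, $t_n\to\infty$, and $u(x_n+\cdot,t_n)\to U\in\cP$ with $U(0)\ge\eta$. Then $E_\infty\ge E_*$, and each positive solution of $Lw=0$ satisfies
\[
\min_{\bar B_1(x_n)}w(t_n)\ge M\int_{B_R(x_n)}w(x,t_n-T)\,dx\qquad\text{for large }n.
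\]
\end{lemma}

\begin{proof}
By compactness there are $R'>R+1$ and $\nu>0$ such that, for all these $U$, the principal eigenvalue in $B_{R'}$ is below $-2\nu$. Let $\varphi$ be the eigenfunction with maximum $1$. By Harnack's inequality, $U\ge c$ on $B_{R'}$ and $\varphi\ge c$ on $B_1$, uniformly in $U$. For a small fixed $\eps$, Lemma \ref{l:pos} and Taylor expansion give
\[
0\le\lim_nE[u(t_n)-\eps\varphi(\cdot-x_n)]\le E_\infty-c\eps^2.
\]
Next, \eqref{kernel} gives $w(t_n-T+1)\ge c\int_{B_R(x_n)}w(t_n-T)$ on $B_{R'}(x_n)$, with $c$ independent of $T$. By \eqref{slow}, $e^{\nu t}\varphi(x-x_n)$ is a subsolution for $L$ on $[t_n-T,t_n]$ when $n$ is large. It remains to take $T$ large.
\end{proof}

Suppose now that (ST) fails for $\phi\le\psi$. Then the solutions $u^\lambda$ with data $\phi+\lambda(\psi-\phi)$, $0\le\lambda\le1$, are all threshold solutions. They are $C^1$ in $(\lambda,x,t)$ for $t>0$, and $w^\lambda=\partial_\lambda u^\lambda$ is a positive solution of the equation linearized at $u^\lambda$.

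\begin{lemma}\label{l:fatou}
Property (ST) holds if, for every threshold solution $u$, every positive solution of $Lw=0$ and all small $\delta>0$,
\begin{equation}\label{growth}
\inf\{w(x,t):x\in\R^N,\ u(x,t)\ge\delta\}\to\infty\qquad\text{as }t\to\infty.
\end{equation}
\end{lemma}

\begin{proof}
Note that \eqref{growth} then holds for all $\delta>0$. If (ST) fails, choose $\delta$, $x_n$ and $t_n\to\infty$ with $u^0(x_n,t_n)\ge\delta$. Then $w^\lambda(x_n,t_n)\to\infty$ for every $\lambda$. This contradicts Fatou's lemma, since $\int_0^1w^\lambda d\lambda=u^1-u^0$ is bounded.
\end{proof}

\section{Bistable Nonlinearity}\label{s:bi}

The main result of this section allows $f$ to degenerate in any way at its zeros.

\begin{thm}\label{t:bi}
Let $f$ be bistable and $N\ge1$. Then (ST) holds. Moreover, $E_\infty=-\infty$ for propagating solutions, $E_\infty=0$ for solutions that go extinct, and $E_\infty>0$ for threshold solutions.
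\end{thm}

We obtain \eqref{growth} from instability at most times, together with a crude bound on the loss at the remaining times. The two lemmas below hold for all three types of $f$. Profiles \emph{along} a set $\cN\subset\mathbb N$ are those obtained with $t_n\in\cN$.

\begin{lemma}\label{l:crit}
Let $u$ be a threshold solution whose profiles along a set $\cN$ of density one form an unstable family. Assume that for all small $\delta>0$:
\begin{enumerate}
\item[(a)] each nonzero profile along $\cN$ has $\sup U>\delta$;
\item[(b)] there is $\eta\in(0,\delta/2]$ such that, for large $n\in\cN$, the solution with datum $\min(u(n),\eta)$ never exceeds $\delta/2$.
\end{enumerate}
Then \eqref{growth} holds and $E_\infty>0$.
\end{lemma}

\begin{proof}
Take $\delta<\limsup\|u\|_\infty$, and let $n<n'$ denote large elements of $\cN$. By (b) the compact set $\Sigma_n=\{u(n)\ge\eta\}$ is not empty, so $E_\infty>0$ by Lemma \ref{l:local}. Put
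\[
\mu_n=\min_{x\in\Sigma_n}\int_{B_1(x)}w(n).
\]
Apply \eqref{kernel} to the difference of $u(n+\cdot)$ and the solution in (b). It shows that for $t\ge n+1$ the set $\{u(t)\ge\delta\}$ lies within distance $C(t-n)$ of $\Sigma_n$. By (a) and compactness there is $R$ such that every profile along $\cN$ with $U(0)\ge\eta$ exceeds $\delta$ somewhere in $B_{R-1}$. So $\Sigma_{n'}$ lies within distance $R-1$ of $\{u(n')\ge\delta\}$. The lower bound in \eqref{kernel} now gives
\begin{equation}\label{loss}
w(t)\ge e^{-C(t-n)}\mu_n\ \text{ on }\{u(t)\ge\delta\},\qquad\mu_{n'}\ge e^{-C(n'-n)}\mu_n.
\end{equation}

Take $T$ from Lemma \ref{l:local}, with $M|B_1|\ge2$. If $n'=n+T$ and $x\in\Sigma_{n'}$, then $\bar B_{R-1}(x)$ meets $\Sigma_n$, because $u_t\to0$ uniformly. Hence $\mu_{n'}\ge2\mu_n$. Now run through the elements of $\cN\cap T\mathbb N$ up to $n$. The gaps longer than $T$ have total length $o(n)$, so $\mu_n\ge e^{cn}$ for large $n$ in this set. Every large $t$ has such an $n$ with $1\le t-n=o(t)$, and \eqref{loss} gives \eqref{growth}.
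\end{proof}

\begin{lemma}\label{l:high}
Let $N\ge3$ and $f_+(a)=o(a^{p_S})$ as $a\to0$. Then (ST) holds, and threshold solutions have $E_\infty>0$.
\end{lemma}

\begin{proof}
Let $u$ be a threshold solution. By \eqref{slow}, $\sum_{n\le T}\|u(n)\|^2\|u_t(n)\|^2=o(T)$. So $\|u\|\|u_t\|\to0$ along a set $\cN$ of density one. We first show that $\|\nabla u\|$ is bounded along $\cN$.

Write $x=(x_1,x')$ and $e(u)=\frac12|\nabla u|^2-F(u)$. Integrating $\partial_1e(u)-\operatorname{div}(u_{x_1}\nabla u)=-u_{x_1}u_t$ over a half-space, we get for a.e.\ $x_1$
\begin{equation}\label{slice}
\int\big(e(u)-u_{x_1}^2\big)dx'\ge-\|\nabla u\|\|u_t\|.
\end{equation}
Let $d(x_1)=\int|\nabla'u|^2dx'$ and $m(x_1)=\int u^2dx'$. The Gagliardo--Nirenberg inequality in $\R^{N-1}$ gives
\[
\int F(u)\,dx'\le C\int u^{2^*}dx'\le Cd\,(dm)^{1/(N-2)}.
\]
So for a small $c>0$ we have $\int e(u)\,dx'\ge\frac12\int u_{x_1}^2dx'$ outside the set $\{x_1:dm\ge c^2\}$. That set has measure at most $\|u\|\|\nabla u\|/c$. Using \eqref{slice} on it, we obtain
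\[
E[u]\ge\tfrac12\|u_{x_1}\|^2-C\|u\|\|u_t\|\|\nabla u\|^2.
\]
Summing over the coordinate directions proves the bound.

Thus the profiles along $\cN$ satisfy $\|U\|_{2^*}+\|\nabla U\|\le C$. By Proposition \ref{p:liou} they form an unstable family. Let $\eps(\delta)=\sup_{0<a\le\delta}f_+(a)/a^{p_S}$. If $\sup U\le\delta$, then
\[
\|\nabla U\|^2\le\int Uf_+(U)\le C\eps(\delta)\|\nabla U\|^2.
\]
This proves (a). Let $z$ be the solution in (b), and let $q\in\{2^*,2\cdot2^*\}$. As long as $z\le\delta$, the H\"older and Sobolev inequalities give
\[
\frac d{dt}\int z^q\le-\Big(c-C\eps(\delta)\|z\|_{2^*}^{4/(N-2)}\Big)\|\nabla z^{q/2}\|^2.
\]
Initially $\|z\|_{2^*}\le C$ and $\|z\|_{2\cdot2^*}\le C\sqrt\eta$. For small $\delta$ both norms are therefore nonincreasing, and \eqref{kernel} gives $z\le C\sqrt\eta$. This proves (b) for small $\eta$. Lemmas \ref{l:crit} and \ref{l:fatou} finish the proof.
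\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bi}]
Propagating solutions are covered by Proposition \ref{p:energy}. A solution that goes extinct is eventually a subsolution of the heat equation. It then tends to zero in $L^2$, hence in $H^1$, and $E_\infty=0$. By Lemma \ref{l:high}, it remains to check the hypotheses of Lemma \ref{l:crit} for $N\le2$. We take $\cN=\mathbb N$.

The constant $\theta$ is not a profile. Otherwise, multiply $u(t_n)$ by a cutoff that vanishes on $B_R(x_n)$ and equals $1$ outside $B_{R+1}(x_n)$. Lemma \ref{l:pos} gives $0\le E_\infty+F(\theta)|B_R|+CR^{N-1}$, which is false for large $R$. So nonzero profiles are not constant. If one were stable, it would be one-dimensional and monotone by Proposition \ref{p:liou}. It would then join two zeros of $f$ with the same value of $F$, whereas $F(\theta)<F(0)<F(1)$. Hence the profiles form an unstable family. Finally, (a) and (b) hold for $\delta<\theta$ and $\eta=\delta/2$, by comparison with solutions of $\dot a=f(a)$.
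\end{proof}

\section{Monostable Nonlinearity}\label{s:mono}

In this section $\theta=0$. For $N\ge3$ we use the following hypothesis.
\begin{enumerate}
\item[(H)] Either $f'(0)>0$, or $f$ is convex near $0$, or $f(a)=o(a^{p_S})$ as $a\to0$.
\end{enumerate}
By Taylor's formula, (H) holds whenever $f$ is of class $C^k$ near zero for an integer $k\ge p_S$. So $C^5$ always suffices, and $C^2$ suffices for $N\ge6$. Also, (H) holds for $u^p(1-u)$ with any real $p\ge1$.

\begin{thm}\label{t:mono}
Let $f$ be monostable, and assume (H) if $N\ge3$. Then (ST) holds.
\end{thm}

For $N\le2$, the profiles of a non-propagating solution are bounded and superharmonic, hence constant, hence zero. So there are no threshold solutions. In view of Proposition \ref{p:aw} and Lemma \ref{l:high}, we assume from here on that $N\ge3$, that $f$ is convex near $0$, and that $f(a)$ is not $o(a^{p_S})$. Since $F(2a)\ge af(a)$ for small $a$, there are $\delta_k\to0$ with $F(\delta_k)\ge c\delta_k^{2^*}$.

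Let $\cP$ be the set of steady states $0\le U\le1$ such that $E[\zeta]\ge0$ for all compactly supported $\zeta\in H^1$ with $0\le\zeta\le U$. This property passes to locally uniform limits, as one sees by using $(\zeta-\eps)_+$. So $\cP$ is compact, and it contains the profiles of all non-propagating solutions.

\begin{lemma}
The set $\cP$ is an unstable family.
\end{lemma}

\begin{proof}
Let $U\in\cP$ and $R_k=A\delta_k^{-2/(N-2)}$. For large fixed $A$, the function $\delta_k\min(1,(2-|x|/R_k)_+)$ has negative energy. So $U<\delta_k$ somewhere in $B_{2R_k}$. Since $U$ is superharmonic, $\int_{B_{2R_k}}U\le C\delta_kR_k^N$.

We now argue as in \cite{DF}. By \cite[Theorem 1.2]{CFRS}, stable $C^2$ solutions in $B_1$ with a nonnegative locally Lipschitz nonlinearity satisfy $\|\nabla U\|_{L^2(B_{1/2})}\le C\|U\|_{L^1(B_1)}$, where $C$ depends only on $N$. If $U$ is stable, rescaling gives $\int_{B_{R_k}}|\nabla U|^2\le C\delta_k^2R_k^{N-2}\le C$. So $\nabla U\in L^2$, and $U$ is constant by Proposition \ref{p:liou}. Since $\inf U=0$, we get $U=0$.
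\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mono}]
We verify \eqref{growth} for any $\delta$ such that $f$ is convex on $[0,\delta]$. Let $z\le u$ be the solution obtained by cutting off $u(1)$ to zero on a large ball, leaving it unchanged outside a slightly larger one. Its energy is as small as we wish. By Lemma \ref{l:local} with $\eta=\delta/2$, we can arrange that $z\le\delta/2$ for large $t$. The function $Z=u-z\ge0$ has compact support at $t=1$, and by convexity
\[
LZ=f(u)-f(z)-f'(u)(u-z)\le0\qquad\text{where }u\le\delta.
\]
If $u(x,t)\ge\delta$ and $t$ is large in terms of $T$, then $Z(x,t-T)\ge\delta/4$. Hence $\int_{B_1(x)}Z(t-T)\ge c$, with $c$ independent of $T$. By Lemma \ref{l:local}, for each $M$ there are $T$ and $t_M>T+1$ such that, for all $\mu>0$,
\begin{equation}\label{step}
t\ge t_M,\quad u(x,t)\ge\delta,\quad w(t-T)\ge\mu Z(t-T)\quad\Longrightarrow\quad w(x,t)\ge M\mu.
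\end{equation}
First take $M=\sup Z$. Choose $\mu$ so that $w\ge\mu Z$ at $t=1$ and on the compact set $\{u\ge\delta,\ 1\le t\le t_M\}$. By the maximum principle, $w\ge\mu Z$ for $1\le t\le t_M$. By \eqref{step} and the maximum principle this extends up to $t_M+T$, and by induction to all times. Now \eqref{step} with arbitrary $M$ gives \eqref{growth}.
\end{proof}

\begin{rmk}
In Theorem \ref{t:mono}, square integrability cannot be replaced by decay at infinity. If $N\ge11$ and $f(u)=u^p$ near zero with $p$ large, there are ordered positive steady states vanishing at infinity \cite[Section 9]{QS}.
\end{rmk}

\section{Ignition Nonlinearity}\label{s:ign}

We come to the case $f=0$ on $[0,\theta]$ with $\theta>0$.

\begin{thm}\label{t:ign}
Let $f$ be of ignition type and $N\ge1$. Then (ST) holds.
\end{thm}

For $N\ge3$ this is contained in Lemma \ref{l:high}. For $N\le2$ we deduce it from the following law.

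\begin{thm}\label{t:law}
Let $f$ be of ignition type, let $u$ be a threshold solution, and put $s=\log t$.
\begin{enumerate}
\item If $N=1$, then $tF(\max u(t))\to\theta^2/(2\pi)$ as $s\to\infty$ outside a set of finite measure.
\item If $N=2$ and $I(s)=\int F(u(x,e^s))\,dx$, then $s\int_s^\infty I\to2\pi\theta^2$ as $s\to\infty$.
\end{enumerate}
\end{thm}

The plan is to confine the reaction zone to $|x|\le C\sqrt t$, to derive Theorem \ref{t:law} from an energy in self-similar variables, and finally to compare $\partial_\lambda u^\lambda$ with the generator of parabolic dilations.

Let $N\le2$ and let $u$ be a threshold solution. Its profiles are bounded and superharmonic, hence constant, so $\limsup\|u\|_\infty\le\theta$. Also $\max u(t)>\theta$ for all $t$, since otherwise $u$ would eventually solve the heat equation. Thus $\max u(t)\to\theta$. After a shift in time, which does not affect the theorems, we assume that $u<\min(1,3\theta/2)$. For $t\ge1$ write
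\[
u=b+v,\qquad b(t)=G(t-1)*u(1),\qquad v(t)=\int_1^tG(t-\tau)*f(u(\tau))\,d\tau,
\]
and put
\[
Q(t)=\int f(u)\,dx,\qquad r(t)=\max\{|x|:u(x,\tau)\ge\theta\text{ for some }\tau\in[1,t]\}.
\]
The slowly decaying part of the data is carried by $b$. The functions $v,\nabla v,D^2v,v_t$ are $O(e^{-|x|^2/4t})$, locally uniformly in $t$. For large $t$,
\begin{equation}\label{basic}
\|D^kb(t)\|_\infty\le C_kt^{-N/4-k/2},\qquad\int_1^tQ\ge\frac{ct^{N/2}}{\log t}.
\end{equation}
The first bound holds because $u(1)\in L^2$. For the second, evaluate $v(\tau)$ at a maximum point of $u(\tau)$. Since $\|f(u)\|_\infty\to0$, we get $c\le\int_1^{\tau-1}Q(\tau')(\tau-\tau')^{-N/2}d\tau'$. Then integrate over $\tau\in[t/2,t]$.

\begin{lemma}\label{l:radius}
For large $T$ we have $r(T)\le C\sqrt T$ if $N=1$, and $r(T)\le C\sqrt T\log^3T$ if $N=2$.
\end{lemma}

\begin{proof}
Fix $R_0$ with $b\le\theta/2$ for $|x|\ge R_0$, $t\ge1$. Choose the axes so that $r=r(T)$ is attained on the positive $x_1$-axis. For each $a\in(R_0,r)$, we have $u\ge\theta$ somewhere on $\{x_1=a\}\times[1,T]$. Otherwise $u$ would stay below a constant smaller than $\theta$ in $\{x_1>a\}$.

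Let $N=1$. The number of zeros of $u(t)-\theta$ is bounded for $t\ge1$, by Sturm's theorem \cite{An}. Also $\frac12u_x^2+F(u)=\int_{-\infty}^xu_xu_t\le\|u_x\|\|u_t\|$. Integrating \eqref{main} over $\{u>\theta\}$, we get
\[
Q\le\frac d{dt}\int(u-\theta)_++C\|u_x\|^{1/2}\|u_t\|^{1/2}.
\]
Combine this with $\frac12\frac d{dt}\|u\|^2+\|u_x\|^2\le\frac32\theta Q$ and $\theta(u-\theta)_+\le u^2/4$. Young's inequality gives
\[
\|u(t)\|^2+\int_1^t\|u_x\|^2\le CP(t),\qquad P(t)=1+\int_1^t\|u_t\|^{2/3}.
\]
Since $E$ decreases and $0\le E\le\frac12\|u_x\|^2$, we have $\int_t^{2t}\|u_t\|^2\le E[u(t)]\le CP(t)/t$ for $t\ge2$. By H\"older's inequality, $P(2t)\le P(t)+C(tP(t))^{1/3}$, and iteration gives $P(t)\le C\sqrt t$. Hence $\int_t^{2t}\|u\|\|u_t\|\le C\sqrt t$. Finally, $\int_1^T|uu_t|(a,t)\,dt\ge3\theta^2/8$ for each $a\in(R_0,r)$. Integrating in $a$ gives $r\le C\sqrt T$.

Let $N=2$ and $1\le\ell\le T$. The function $(\xi,\tau)\mapsto v(a,\ell\xi,T\tau)$ on $\R\times[1/T,1]$ reaches $\theta/2$ and has Lipschitz constant at most $CT$. A disc of radius $c/T$ has $H^1$ capacity of order $1/\log T$. Therefore
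\begin{equation}\label{cap}
\int_1^T\!\!\int_{\{x_1=a\}}\big(v^2+\ell^2|\nabla v|^2+T^2v_t^2\big)\ge\frac{c\ell T}{\log T}.
\end{equation}
We have $\|v(t)\|^2\le Ct$ and $\int_1^\infty\|v_t\|^2<\infty$. Moreover,
\[
\int_1^T\|\nabla v\|^2\le\int_1^TQ\le C\int_{B_{r+\sqrt T}}v(T)\le C(r+\sqrt T)\sqrt T.
\]
Integrate \eqref{cap} in $a$, with $\ell=\sqrt T/\log^2T$. This gives $r-R_0\le C\sqrt T\log^3T+Cr/\log T$, and the claim follows.
\end{proof}

Let $y=x/\sqrt t$ and $s=\log t$. In the rest of the paper $U,V,\beta$ denote $u,v,b$ as functions of $(y,s)$. With $g=e^sf(U)\ge0$ and $K=e^{|y|^2/4}$,
\begin{equation}\label{ss}
V_s=\Delta V+\tfrac12y\cdot\nabla V+g=K^{-1}\operatorname{div}(K\nabla V)+g,
\end{equation}
and $U$ solves the same equation. Define
\[
\cD=\int|\nabla V|^2K,\qquad\cF=e^s\!\int F(U)K,\qquad\cE=\tfrac12\cD-\cF,\qquad J=\int V_s^2K+\cF.
\]
The weighted setting, and the inequality $\frac N2\int V^2K\le\cD$, are those of Escobedo and Kavian \cite{EK}. The key point below is that $K$ is a superposition of the weights in Lemma \ref{l:pos}.

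\begin{lemma}\label{l:weighted}
We have $\int_0^\infty J\,ds<\infty$. For large $s$, $0\le\cE\le C$ and
\begin{equation}\label{diss}
|\cE'+J|\le e^{-s/5}(\cE_++J).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{ss}, $\cE'=-J-\int g\beta_sK$. For large $s$, on the support of $g$ we have $V\ge\theta/2$ and $|\beta_s|\le Cs^3e^{-s/4}$. Also
\begin{equation}\label{test}
\int gVK=\cD+\int VV_sK\le C(\cD+J).
\end{equation}
Since $\cD\le2\cE+2J$, this proves \eqref{diss}.

The function $\zeta=V+\beta\min(1,2V/\theta)$ satisfies $0\le\zeta\le U$, and $F(\zeta)=F(U)$ for large $s$. Apply Lemma \ref{l:pos} to its truncations, and integrate in $\mathbf c$ using
\[
\int_{\R^N}e^{\mathbf c\cdot x-|\mathbf c|^2t}d\mathbf c=(\pi/t)^{N/2}e^{|x|^2/4t}.
\]
Since $\beta+|\nabla\beta|\le Ce^{-s/4}$, we get $\cF\le\frac12\int|\nabla\zeta|^2K\le(\frac12+Ce^{-s/4})\cD$. So if $\cE<0$, then $|\cE|\le Ce^{-s/4}J$, and \eqref{diss} gives $\cE'\le-ce^{s/4}|\cE|$. If this happened at a large $s$, then $|\cE|$ would grow at least like $\exp(ce^{s/4})$. But $-\cE\le\cF\le\exp(Cs^6)$ by Lemma \ref{l:radius}. Hence $\cE\ge0$, and the other claims follow from \eqref{diss} by Gronwall's inequality.
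\end{proof}

In particular, $J\to0$ outside a set of finite measure. We also record an estimate outside the reaction zone. Suppose that $r(t)\le\Lambda\sqrt t$ for all $t\ge1$. Let $|\xi|\le\Lambda\sqrt t$ if $N=1$, and $\xi=0$ if $N=2$. Then, for large $t$,
\begin{equation}\label{outer}
-(x-\xi)\cdot\nabla v\ge0\ \text{ if }|y|\ge2\Lambda,\qquad-(x-\xi)\cdot\nabla v\ge\frac c{\log t}\ \text{ if }2\Lambda\le|y|\le3\Lambda.
\end{equation}
Indeed, a source at $(x',\tau)$ contributes the kernel $\frac{(x-\xi)\cdot(x-x')}{2(t-\tau)}G\ge cG$, and we apply \eqref{basic} to the sources with $\tau\le t/2$.

\begin{lemma}\label{l:one}
Let $N=1$ and $r(t)\le\Lambda\sqrt t$ for $t\ge1$. Then part 1 of Theorem \ref{t:law} holds. Moreover, for large $t$ there is a continuous function $\xi(t)$ such that $|\xi|\le\Lambda\sqrt t$ and $(x-\xi)u_x\le0$ for $|y|\le2\Lambda$.
\end{lemma}

\begin{proof}
Take any sequence $s\to\infty$ along which $J\to0$. We pass to subsequences freely. Since $\cD$ is bounded, $V$ and $U$ converge uniformly to a function $\bar V$ with $\bar V(\pm\infty)=0$ and $\max\bar V=\theta$. In $L^2_{loc}$, $U_y$ is bounded and $U_s\to0$. In $L^1$, $e^sF(U)\to0$. The function
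\[
H=K^2\big(\tfrac12U_y^2+e^sF(U)\big)\quad\text{satisfies}\quad H_y=K^2\big(U_yU_s+ye^sF(U)\big).
\]
So $H$ tends locally uniformly to a constant $h_0$, and $(KU_y)^2\to2h_0$ in $L^1_{loc}$. Since $(KU_y)_y\le KU_s$, Helly's theorem shows that $KU_y$ converges pointwise to a nonincreasing function. Thus $K\bar V'=\sqrt{2h_0}\operatorname{sgn}(y_0-y)$ for some $y_0$. The conditions on $\bar V$ force $y_0=0$ and $\sqrt{2\pi h_0}=\theta$. Evaluating $H$ at a maximum point of $U$, which tends to $0$, proves part 1.

By \eqref{basic} and \eqref{outer}, $yU_y<0$ at $y=\pm2\Lambda$ for all large $s$. By \cite{An}, the zeros of $U_y$ between these points are eventually simple, and they form finitely many $C^1$ curves. If there is more than one curve, one of them consists of nondegenerate local minima. Along it $u$ increases strictly, its derivative being $u_{xx}+f(u)>0$. Since $\max u\to\theta$, we have $u<\theta$ on this curve. So $H=0$ there, which contradicts $h_0>0$. The single curve is therefore the maximum point $\xi(t)$.
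\end{proof}

The limit above is $\bar V=\theta\operatorname{erfc}(|y|/2)$. An analogous profile appears in \cite{DLZ} for a free boundary problem. In the plane we replace Sturm's theorem by reflection, with a barrier that absorbs the effect of $b$.

\begin{lemma}\label{l:planes}
Let $N=2$ and $a_0(t)=\sqrt t/\log^4t$. For large $t$,
\begin{equation}\label{star}
x\cdot\nabla u\le a_0(t)|\nabla u|\qquad\text{if }|y|^2\le\log\log t,
\end{equation}
and $\{U(s)\ge\theta\}$ lies in the ball $|y|\le2s^{-4}+C\|V(s)\|$. In particular, $r(t)=o(\sqrt t)$.
\end{lemma}

\begin{proof}
We first improve Lemma \ref{l:radius}. Let $\rho=r(T)/\sqrt T\ge1$. Integrate \eqref{cap} over $a\in(r/2,r)$, with $\ell=\sqrt T$. In this region $|y|\ge\rho/2$, so $1+|y|^2\le Ce^{-\rho^2/32}K$. We obtain
\[
\frac{c\rho}{\log T}\le Ce^{-\rho^2/32}\int_0^{\log T}(\cD+J)\,ds\le Ce^{-\rho^2/32}\log T.
\]
So for large $T$, with $\Lambda^2=C\log\log T$ and a suitable $C\ge4$, we have $r(t)\le(\Lambda/2-1)\sqrt t$ for all $t\in[1,T]$.

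Fix any direction $e_1$ and any $a\in[a_0(T),\Lambda\sqrt T/2]$. Put $t_1=(2a/\Lambda)^2$ and $z=(x-ae_1)/\sqrt t$, and let $x^*$ be the reflection of $x$ in $\{x_1=a\}$. In the region $z_1>0$, $t_1\le t\le T$, let $W=u(x^*,t)-u(x,t)$. Write $W=W^b+W^v$ according to $u=b+v$. Then $W_t=\Delta W+hW$, where $h$ is bounded and vanishes for $|z|\ge\Lambda$.

Let $\chi$ be a fixed smooth nondecreasing function of $|z|/\Lambda$, equal to $0$ for $|z|\le\Lambda$ and to $1$ for $|z|\ge2\Lambda$. Since $W^b$ is caloric and odd in $z_1$, \eqref{basic} gives
\begin{equation}\label{tail}
|W^b|\le Ct^{-1/2}z_1,\qquad|(\partial_t-\Delta)(\chi W^b)|\le Ct^{-3/2}z_1\mathbf 1_{\{\Lambda<|z|<2\Lambda\}}.
\end{equation}
All sources $(x',\tau)$ with $\tau\le t_1$ satisfy $|x'|\le a-\sqrt{t_1}$. So each contributes at least $(1-e^{-z_1})G(x^*-x',t_1-\tau)$ to the kernel of $W^v(t_1)$. Keeping those with $\tau\le t_1/2$ and using \eqref{basic}, we get
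\begin{equation}\label{start}
W^v(t_1)\ge\frac c{\log T}(1-e^{-z_1})e^{-(|z|+\Lambda)^2/2}\ge\eps z_1(1+|z|^4)e^{-|z|^2},\qquad\eps=\frac{e^{-C\Lambda^2}}{\log T}.
\end{equation}

Let $q=(|z|^2-\Lambda^2)_+$, $P=30\Lambda^2$ and $\Psi=(t_1/t)^Pz_1q^2e^{-|z|^2}$. For $|z|>\Lambda$, a direct computation gives
\[
t(\Delta-\partial_t)\Psi=(t_1/t)^Pz_1e^{-|z|^2}\Big[\big(P-\tfrac{15}2+3|z|^2\big)q^2+16q+8|z|^2-14|z|^2q\Big].
\]
The bracket is at least $\Lambda^2(7q^2-14q+8)\ge1$. Furthermore,
\[
\eps(t_1/T)^Pe^{-4\Lambda^2}\ge e^{-C(\log\log T)^2},
\]
which is much larger than $t_1^{-1/2}$ for large $T$. By \eqref{tail} and \eqref{start}, $W-\chi W^b-\eps\Psi$ is therefore a supersolution for $\partial_t-\Delta-h$ and is nonnegative at $t_1$. It vanishes for $z_1=0$, so it stays nonnegative. Hence
\[
u(x^*,T)\ge u(x,T)\qquad\text{if }x_1\ge a,\ |x|\le\Lambda\sqrt T/2.
\]

It follows that $x\cdot\nabla u(T)\le0$ for $a_0(T)\le|x|\le\Lambda\sqrt T/2$, which gives \eqref{star}. It also follows that $u(x,T)\ge u(x',T)$ whenever $|x|+2a_0(T)\le|x'|\le\Lambda\sqrt T/2$. So if $U(y')\ge\theta$, then $V\ge\theta/2$ on the ball of radius $|y'|-2s^{-4}$, which gives the second claim. Finally, $\|V\|=\|v\|/\sqrt t\to0$ by \eqref{slow}.
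\end{proof}

\begin{lemma}
Part 2 of Theorem \ref{t:law} holds.
\end{lemma}

\begin{proof}
Here $Q=\int g\,dy$ and $I=e^s\int F(U)\,dy\le J$. We first work along any sequence $s\to\infty$ on which $J\to0$, and put $\tilde J=J+s^{-8}$. Then $\cD$ is bounded, and so is $Q$ by \eqref{test}. Since $g\nabla U=e^s\nabla F(U)$,
\begin{equation}\label{poh}
\int g\,y\cdot\nabla V=-2I+O(e^{-s/2}).
\end{equation}
Multiply \eqref{ss} by $y\cdot\nabla V$ and use $\int\Delta V\,y\cdot\nabla V=0$. This gives $\|y\cdot\nabla V\|^2\le C\tilde J$. Also $\|V\|^2=-\int V\,y\cdot\nabla V$. So $V$ and $h=V+\frac12y\cdot\nabla V-V_s$ are $O(\tilde J^{1/2})$ in $L^2$. By Lemma \ref{l:planes}, $g$ is supported in $|y|\le C\tilde J^{1/2}$.

Let $\Gamma$ be the fundamental solution of $1-\Delta$. It is positive and radially decreasing. As $y\to0$, $\Gamma\sim\frac1{2\pi}\log\frac1{|y|}$ and $y\cdot\nabla\Gamma\to-\frac1{2\pi}$. By \eqref{ss},
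\[
V=\Gamma*g+\Gamma*h,\qquad\|\Gamma*h\|_{H^2}\le C\tilde J^{1/2}.
\]
Evaluate this at a maximum point of $U$. Since $g\le Ce^s$, the points within distance $e^{-s/2}/s$ contribute $o(1)$ to $\Gamma*g$. Therefore
\begin{equation}\label{Qlow}
Q\ge(4\pi\theta-o(1))/s.
\end{equation}
By symmetrization,
\[
\int g\,y\cdot\nabla(\Gamma*g)=\frac12\iint g(y)g(y')\,(y-y')\cdot\nabla\Gamma(y-y')=-(1+o(1))\frac{Q^2}{4\pi}.
\]
Since $g\ge0$ and $g=(1-\Delta)V-h$,
\[
\Big|\int g\,y\cdot\nabla(\Gamma*h)\Big|\le C\tilde J^{1/2}\|g\|_{H^{-1}}\big\||\nabla\Gamma*h|\big\|_{H^1}\le C\tilde J(\cD+\tilde J)^{1/2}.
\]
Comparing with \eqref{poh}, we first get $Q^2\le C\tilde J$. By \eqref{Qlow}, $J\ge c/s^2$, so $\tilde J\sim J$. Next, \eqref{test} gives $\cD\le(\theta+o(1))Q+\sqrt{\cD J}$. Hence $\cD\le\theta Q+o(\sqrt J)\to0$. Comparing with \eqref{poh} again, and using $I\le J$ and $2\cE\le\cD$, we conclude that
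\begin{equation}\label{two}
I=\frac{Q^2}{8\pi}+o(J),\qquad\cE^2\le(2\pi\theta^2+o(1))J.
\end{equation}

By Lemma \ref{l:weighted}, $\cE$ has a limit as $s\to\infty$, and by \eqref{two} the limit is zero. So the inequality in \eqref{two} and the bound $J\ge c/s^2$ hold as $s\to\infty$ without restriction, being trivial where $J$ stays away from zero. Now \eqref{diss} reads $\cE'=-(1+o(1))J$. Thus $(1/\cE)'\ge(1-o(1))/(2\pi\theta^2)$, and
\[
\int_s^\infty I\le\int_s^\infty J=(1+o(1))\cE(s)\le\frac{2\pi\theta^2+o(1)}s.
\]
Conversely, for each $\eps>0$, \eqref{Qlow} and \eqref{two} give $I\ge(2\pi\theta^2-\eps)s^{-2}-\eps J$ outside a set of finite measure. Integrating gives the matching lower bound.
\end{proof}

Theorem \ref{t:law} is now proved. Since $f(u)\ge0$, a parabolic dilation of $u$ is a subsolution. Rescaling was already used for this problem in \cite{Z,DM}. For $L^2$ data a dilation need not lie below a larger solution near infinity. We make up for this by letting the dilation rate decrease slowly. Set
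\[
\kappa(t)=1+\int_t^\infty\tau^{-1-N/4}\log^2\tau\,d\tau,\qquad\sigma(t)=2\kappa(1)+2\int_1^t\kappa.
\]
These functions do not depend on $u$. They satisfy $\sigma\ge2t\kappa$ and $\sigma/t\to2$.

\begin{lemma}\label{l:cone}
For every positive solution of $Lw=0$ there is $j\in\mathbb N$ such that, wherever $t\ge j$ and $u>\theta$,
\begin{equation}\label{cone}
jw+\sigma u_t\ge\begin{cases}-j\sqrt t\,|u_x|,&N=1,\\-\kappa\,x\cdot\nabla u,&N=2.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Fix $\Lambda$ with $r(t)\le\Lambda\sqrt t$ for all $t\ge1$. If $N=1$, take $\xi$ from Lemma \ref{l:one}, let $k=O(\sqrt t)$ be a primitive of $\kappa'\xi$, and put $\gamma=0$. If $N=2$, put $\xi=k=0$ and $\gamma=1/\log t$, so that $-\gamma'=|\kappa'|a_0$. The operator $\cZ=(\kappa x-k)\cdot\nabla+\sigma\partial_t$ satisfies
\[
L\cZ u=2\kappa f(u)+\kappa'(x-\xi)\cdot\nabla u,\qquad(\partial_t-\Delta)\cZ b=\kappa'(x-\xi)\cdot\nabla b.
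\]
Let $\chi(|y|)$ be a smooth cutoff, equal to $0$ for $|y|\le2\Lambda$ and to $1$ for $|y|\ge3\Lambda$. Put
\[
\mathbf p=\nabla u-\chi\nabla b,\qquad Z=\cZ u-\chi\cZ b-\gamma|\mathbf p|.
\]
On the support of $\chi$ we have $f'(u)=0$. By \eqref{basic} and Kato's inequality, in the weak sense,
\[
LZ\ge\kappa'(x-\xi)\cdot\mathbf p-\gamma'|\mathbf p|-Ct^{-1-N/4}\mathbf 1_{\{2\Lambda<|y|<3\Lambda\}}.
\]
The right-hand side is nonnegative for $t\ge t_0$, if $t_0$ is large. For $|y|\le2\Lambda$ this follows from Lemma \ref{l:one} or \eqref{star}. For $|y|\ge3\Lambda$ it follows from \eqref{outer}. In between, \eqref{basic} and \eqref{outer} show that the first term is at least $ct^{-1-N/4}\log t$.

For $t=t_0$ and large $|x|$ we have $Z=\cZ v-\gamma|\nabla v|$. A source at $x'$ of age $d\le t_0-1$ contributes to this a kernel not smaller than
\[
\frac{G(x-x',d)}{2d}\Big[\Big(\frac\sigma{2d}-\kappa\Big)|x-x'|^2-C(1+|x|)\Big].
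\]
Since $\sigma\ge2t_0\kappa$, we get $Z(t_0)\ge0$ outside a compact set. So $jw+Z\ge0$ at $t_0$ for large $j$. As $Z$ is bounded on finite time intervals, the maximum principle extends this to $t\ge t_0$. Where $u>\theta$ we have $Z\le\cZ u$, and \eqref{cone} follows after increasing $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ign}]
Let $N\le2$, suppose that (ST) fails, and take $u^\lambda$, $w^\lambda$ from Section \ref{s:prelim}. Since $u^\lambda\le u^1$, one shift in time normalizes all these solutions. For each $j$, the set of $\lambda$ for which $(u^\lambda,w^\lambda)$ satisfies the conclusion of Lemma \ref{l:cone} is closed. These sets cover $[0,1]$. By Baire's theorem, one of them contains an interval $[\lambda_0,\lambda_1]$ with $d:=2(\lambda_1-\lambda_0)/j>0$.

For large $s$, solve $t'(\lambda)=\sigma(t)/j$ with $t(\lambda_0)=e^s$, and write $t(\lambda_1)=e^{S(s)}$. In the variable $\log t$ this is an autonomous equation whose right-hand side tends to $2/j$. So $S(s)-s\to d$ and $S'(s)\to1$.

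Let $N=1$. Applying \eqref{cone} at maximum points shows that $\max u^\lambda(t(\lambda))$ is nondecreasing in $\lambda$. Hence
\[
e^{S}F\big(\max u^{\lambda_1}(e^{S})\big)\ge e^{S-s}\,e^sF\big(\max u^{\lambda_0}(e^s)\big).
\]
Let $s\to\infty$, with $s$ and $S(s)$ outside the exceptional sets in Theorem \ref{t:law}. We get $1\ge e^d$, a contradiction.

Let $N=2$. Multiplying \eqref{cone} by $f(u^\lambda)$ and integrating, we obtain
\[
\frac d{d\lambda}\int F\big(u^\lambda(x,t(\lambda))\big)dx\ge-\frac\kappa j\int x\cdot\nabla F(u^\lambda)\,dx\ge\frac2j\int F(u^\lambda)\,dx.
\]
So $I^{\lambda_1}(S(s))\ge e^dI^{\lambda_0}(s)$. Integrate over $(s,\infty)$, multiply by $s$ and apply Theorem \ref{t:law}. Again we get $1\ge e^d$, a contradiction.
\end{proof}

\end{document}
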